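\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem*{definition}{Definition}

\newcommand{\IC}{\mathbb{C}} \newcommand{\IZ}{\mathbb{Z}} \newcommand{\IP}{\mathbb{P}}
\newcommand{\sA}{\mathsf{A}} \newcommand{\sC}{\mathsf{C}} \newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}} \newcommand{\sN}{\mathsf{N}} \newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}} \newcommand{\sT}{\mathsf{T}} \newcommand{\sU}{\mathsf{U}}
\newcommand{\sW}{\mathsf{W}} \newcommand{\sX}{\mathsf{X}} \newcommand{\sY}{\mathsf{Y}}
\newcommand{\cB}{\mathscr{B}} \newcommand{\cJ}{\mathscr{J}} \newcommand{\cS}{\mathscr{S}}
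\newcommand{\cO}{\mathcal{O}}
\newcommand{\Db}{\sD^b} \newcommand{\Dsg}{\sD_{\mathrm{sg}}}
\newcommand{\id}{\mathrm{id}} \newcommand{\too}{\longrightarrow}
\newcommand{\sod}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\rhom}{\mathsf{hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\coh}{\mathsf{coh}}
\DeclareMathOperator{\cone}{\mathsf{cone}}
\DeclareMathOperator{\gr}{\mathsf{gr}}
\DeclareMathOperator{\HH}{\mathsf{HH}}

\begin{document}

\title{Finite group actions without invariant t-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Broomhead, Pauksztello and Ploog asked whether an action of a finite group on a derived category always preserves a heart. We show that the answer is negative for every non-trivial finite group $G$: there is a finite-dimensional complex algebra $\Lambda$ of finite global dimension and an action of $G$ on $\Db(\Lambda)$ which is free on the set of bounded t-structures. In particular, no non-trivial orbit of bounded t-structures can be averaged. The obstruction lies in the negative K-theory of the equivariant category. On the way, we prove that every finite group action on a proper dg category with a full exceptional collection extends to the derived category of a finite-dimensional algebra.
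\end{abstract}

\maketitle

{\small
\setcounter{tocdepth}{1}
\tableofcontents
}

\section*{Introduction}

\noindent
A bounded t-structure, in the sense of Beilinson, Bernstein and Deligne \cite{BBD}, describes a triangulated category in terms of an abelian category, its heart. Derived categories usually have many hearts, and their autoequivalences move these around. This is why a derived category can be much more symmetric than the algebra or variety it comes from.

One might hope that \emph{finite} groups of symmetries are always explained by a suitable heart. Prompted by Sosna's work on equivariant categories \cite{Sosna}, Broomhead, Pauksztello and Ploog \cite{BPP} call an action `abelian' if it has an invariant t-structure, and hence an invariant heart, and they ask whether all finite group actions are abelian. As the trivial t-structures are always invariant, we understand the question to be about bounded ones. Their approach is to average the orbit of a given t-structure, by taking the extension closure or the intersection of the aisles. They show that averaging works for compactly generated t-structures in big categories and for Dynkin quivers, and that it can fail for tame quivers. However, the failure of one average says nothing about other orbits. This leaves two questions:
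\begin{itemize}
\item Does every finite group action on the derived category of an algebra preserve \emph{some} bounded t-structure?
\item If not, does the equivariant category at least have a bounded t-structure?
\end{itemize}
Our main result answers both negatively, already for involutions. We work over $\IC$.

\begin{introtheorem} \label{thm:main}
For every finite group $G$ there is a finite-dimensional algebra $\Lambda$ of finite global dimension and an action of $G$ on $\Db(\Lambda)$ such that:
\begin{itemize}
\item[(a)] no element $g\neq1$ of $G$ preserves a bounded t-structure on $\Db(\Lambda)$;
\item[(b)] for every subgroup $H\neq1$, the equivariant category $\Db(\Lambda)^H$ has no bounded t-structure.
\end{itemize}
\end{introtheorem}

Thus $G$ acts freely on bounded t-structures, on silting objects and on stability conditions, and no non-trivial orbit of bounded t-structures has a least upper or a greatest lower bound. The defect cannot be repaired by adding semi-orthogonal components; see Corollary~\ref{cor:consequences}.

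We do not attempt to classify the t-structures on $\Db(\Lambda)$. Instead we use the theorem of Antieau, Gepner and Heller \cite{AGH} that $K_{-1}$ vanishes in the presence of a bounded t-structure. The first part of the paper produces an action for which this obstruction is non-zero.

\begin{introtheorem} \label{thm:cyclic}
For every prime $p$ there is a proper dg category $\sD$ with a full exceptional collection and an action of $G=\IZ/p$ such that $K_{-1}(\sD^G)\neq0$.
\end{introtheorem}

The category $\sD$ is glued from two pieces along the singularity category of a node. The first piece is a nodal orbifold curve, on which $G$ acts through a torsion line bundle. The ranks of an invariant object on the two branches are divisible by $p$. The second piece has trivial action, and all its objects have equal ranks on the two branches. Hence an object of rank one on a single branch comes from neither piece, and this is a class in $K_{-1}$. The second piece can be thought of as the Fukaya category of a surface of large genus with one boundary component. It does not fit the node at first, because the grading winds around the boundary. We cancel the winding by a local system of categories, whose fibre has a power of the suspension as a product of commutators.

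The second part of the paper passes from dg categories to ordinary algebras. It applies to all actions, and may be of independent use.

\begin{introtheorem} \label{thm:tilting}
Let a finite group $G$ act on a proper dg category $\sT$ with a full exceptional collection. Then there is a finite-dimensional algebra $\Lambda$ of finite global dimension and an action of $G$ on $\Db(\Lambda)$ such that $\sT$ is equivariantly equivalent to an invariant admissible subcategory of $\Db(\Lambda)$.
\end{introtheorem}

The difficulty is that there may be no invariant silting object to start from. We begin with an arbitrary one and enlarge the category symmetrically, removing the lowest negative self-extensions in each step.

Several ideas in the construction have precedents. Embeddings of exceptional collections into better behaved categories, without a group, were studied by Orlov \cite{Orlov-gluing}. Gluing along a singularity category is in the spirit of Efimov's neighbourhoods of infinity \cite{Efimov}, and of the gluing of surfaces along punctures by Pascaleff and Sibilla \cite{PS}. For Fukaya categories of surfaces see \cite{HKK}, and for versions with coefficients see \cite{HKS,Mamaev}. These works serve as motivation only; the categories we need are defined directly.


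\section{Preliminaries} \label{sec:prelim}

\noindent
By a \emph{category} we mean a small, idempotent complete, pretriangulated dg category over $\IC$, or equivalently the associated $\IC$-linear stable $\infty$-category. Functors are exact and $\IC$-linear, and the suspension is denoted by $\Sigma$. Fibre products are homotopy fibre products; quotients and tensor products are idempotent completed. We use the following notation:

\medskip\noindent
\begin{tabular}{@{} p{0.14\textwidth} @{} p{0.86\textwidth} @{}}
$\rhom(x,y)$, & the morphism complex, with cohomology groups $\Hom^i(x,y)$, \\
$\sod{x}$,    & the thick subcategory generated by $x$, \\
$\Aut(\sT)$,  & the group of isomorphism classes of autoequivalences of $\sT$, \\
$\HH^i(\sT)$, & Hochschild cohomology, i.e.\ $\Hom^i(\id,\id)$ in the category of functors, \\
$\Dsg$,       & the singularity category $\Db/\per$ of an algebra or a curve.
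\end{tabular}

\medskip\noindent
A category is \emph{proper} if all $\rhom(x,y)$ have finite-dimensional total cohomology. If $\sF$ has a full exceptional collection, then $K_0(\sF\otimes\sT)=K_0(\sF)\otimes K_0(\sT)$ for every $\sT$.

\subsection{K-theory}
We need two facts about non-connective K-theory. The first is \cite[Theorem 1.1]{AGH}.

\begin{theorem}[Antieau, Gepner, Heller] \label{thm:AGH}
If $\sT$ has a bounded t-structure, then $K_{-1}(\sT)=0$.
\end{theorem}

The second is that a thick subcategory $\sN\subset\sT$ gives a natural long exact sequence relating the K-groups of $\sN$, $\sT$ and $\sT/\sN$; see \cite{Schlichting,BGT}. Consequently, a functor $\sT\to\sT'$ which is fully faithful on $\sN$ gives an exact Mayer--Vietoris sequence
\begin{equation} \label{eq:MV}
K_0(\sT) \too K_0(\sT/\sN)\oplus K_0(\sT') \too K_0(\sT'/\sN) \too K_{-1}(\sT).
\end{equation}

\subsection{Group actions}
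An \emph{action} of a finite group $G$ is always homotopy coherent; in particular it gives an action on the triangulated category in the sense of \cite[\S7]{BPP}. The \emph{equivariant category} $\sT^G$ is the category of homotopy fixed points. The induction functor $x\mapsto\bigoplus_g gx$ is left and right adjoint to the forgetful functor $\sT^G\to\sT$. Since $|G|$ is invertible, each object of $\sT^G$ is a summand of an induced object.

\begin{lemma} \label{lem:equivariant}
Let $G$ act on $\sT$.
\begin{itemize}
\item[(i)] If $\sN$ is an invariant thick subcategory, then $\sT^G/\sN^G\cong(\sT/\sN)^G$.
\item[(ii)] An invariant bounded t-structure on $\sT$ induces a bounded t-structure on $\sT^G$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Induction and the forgetful functor respect the subcategories, so the adjunction descends to $\sT^G/\sN^G$. Hence, on both sides, morphisms from the object induced by $x$ to an object $y$ are given by $\rhom_{\sT/\sN}(x,y)$. These induced objects generate both sides.

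(ii) This is the observation of \cite[\S7]{BPP}: truncation triangles are functorial, so they inherit linearisations. Boundedness is tested on underlying objects.
\end{proof}

\subsection{Projections and fibre products}

\begin{definition}
A functor $f\colon\sT'\to\sT$ is a \emph{projection} if it has a fully faithful left adjoint and its kernel has a full exceptional collection.
\end{definition}

In this case $\sT'$ has a semi-orthogonal decomposition into $\ker f$ and ${}^\perp\ker f\cong\sT$. So if $\sT$ has a full exceptional collection, then so has $\sT'$. Compositions and finite products of projections are projections.

\begin{lemma} \label{lem:projection}
Let $f\colon\sT'\to\sT$ be a projection.
\begin{itemize}
\item[(i)] For every functor $h\colon\sS\to\sT$, the functor $\sS\times_\sT\sT'\to\sS$ is a projection with kernel $\ker f$.
\item[(ii)] If $f$ is $G$-equivariant, then $K_{-1}(\sT^G)$ is a direct summand of $K_{-1}(\sT'^G)$.
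\end{itemize}
\end{lemma}

\begin{proof}
(i) If $l$ is the left adjoint of $f$, then $s\mapsto(s,lhs)$ is a fully faithful left adjoint. (ii) The subcategory ${}^\perp\ker f$ is invariant, and $f$ restricts to an equivariant equivalence from it to $\sT$. Hence $\sT^G$ is a retract of $\sT'^G$.
\end{proof}

\begin{lemma} \label{lem:pullback}
Let $\kappa\colon\sC\to\sA$ be a functor and $\sN\subset\sC$ a thick subcategory. Suppose that $\kappa$ induces quasi-isomorphisms on $\rhom(n,c)$ and on $\rhom(c,n)$ for all $n\in\sN$ and $c\in\sC$. Then
\[ \sC \cong \sC/\sN\times_{\sA/\sN}\sA. \]
\end{lemma}

\begin{proof}
The fibre of $\rhom_\sC(c,c')\to\rhom_{\sC/\sN}(c,c')$ is the colimit of $\rhom(c,n)$ over all $n\to c'$ with $n\in\sN$. By assumption, this is also the fibre of $\rhom_\sA(\kappa c,\kappa c')\to\rhom_{\sA/\sN}(\kappa c,\kappa c')$. So $\sC$ embeds into the fibre product as a thick subcategory, and it contains the objects $(0,n)$.

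Let $(e,a)$ be an object of the fibre product. After adding its suspension, we may assume that $e$ is the image of some $c\in\sC$. The isomorphism $\kappa c\cong a$ in $\sA/\sN$ is represented by a roof $\kappa c\leftarrow b\to a$ with cones in $\sN$. Hence $(e,\kappa c)$, $(e,b)$ and $(e,a)$ differ by objects $(0,n)$, and they all lie in $\sC$.
\end{proof}


\section{Suspensions as products of commutators} \label{sec:coefficients}

\noindent
In this section we construct the category of coefficients. Only the properties listed in the following proposition will be used later.

\begin{proposition} \label{prop:coefficients}
There are a proper category $\sF$ with a full exceptional collection, an odd number $r\geq3$, autoequivalences $\Psi_1,\ldots,\Psi_r$ of $\sF$ and a surjective homomorphism $\lambda\colon K_0(\sF)\to\IZ$ such that:
\begin{itemize}
\item[(i)] $\HH^0(\sF)=\IC$, and $\HH^i(\sF)=0$ for $i<0$;
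\item[(ii)] $\lambda\circ\Psi_i=\lambda$ for all $i$;
\item[(iii)] $\Sigma^{2r-2}\,\Psi_r\cdots\Psi_2\Psi_1\cong\Psi_1\Psi_2\cdots\Psi_r$.
\end{itemize}
\end{proposition}

Let $E$ be the elliptic curve with an action of the group $\mu_3$ of third roots of unity fixing the origin. Let $\mu_3$ act diagonally on $E\times E$, and put $\sF_0=\Db([E\times E/\mu_3])$.

\begin{lemma} \label{lem:rational}
The category $\sF_0$ has a full exceptional collection.
\end{lemma}

\begin{proof}
The fixed points are isolated, so the quotient stack is the canonical stack of the surface $(E\times E)/\mu_3$. Let $S$ be the minimal resolution of this surface. By Ishii and Ueda \cite[Theorem 1.4]{IU}, $\sF_0$ has a semi-orthogonal decomposition into $\Db(S)$ and an exceptional collection.

Global sections of $\Omega^1_S$ and of $\omega_S^{2}$ pull back to invariant sections on the complement of the fixed points, and these extend to $E\times E$. A generator of $\mu_3$ acts on the two spaces of sections on $E\times E$ by $\zeta$ and $\zeta^4$, for a primitive third root of unity $\zeta$. So there are no non-zero invariants, and $S$ is rational by Castelnuovo's criterion. Rational surfaces have full exceptional collections by \cite{Orlov-blowup}.
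\end{proof}

\begin{lemma} \label{lem:commutator}
The functor $\Sigma^6$ lies in the commutator subgroup of $\Aut(\sF_0)$.
\end{lemma}

\begin{proof}
Let $H$ be the centraliser of $\mu_3$ in $\Aut(\Db(E\times E))$. It contains $\Sigma$, the group $\mathrm{GL}_2(\IZ)$ of automorphisms of $E\times E$, the twist $L$ by $\cO(0\times E)$, and the Fourier--Mukai transform $\Phi$ given by the Poincar\'e bundle in the first factor. Up to the inversion of $E$, both $\Phi^2$ and $(L\Phi)^3$ are isomorphic to $\Sigma^{-1}$ by \cite[Theorem 3.13]{Mukai}. Thus
\[ \Phi^4\cong\Sigma^{-2}\cong(L\Phi)^6. \]
The function $\wp(x)-\wp(y)$ shows that the sum of the diagonal and the antidiagonal is linearly equivalent to $2(0\times E)+2(E\times0)$. The twists by these four curves are all conjugate to $L$ under $\mathrm{GL}_2(\IZ)$. So in the abelianisation of $H$ we have $L^2=L^4$, that is $L^2=1$. The displayed relations then give $\Phi^2=1$ and $\Sigma^2=1$ in the abelianisation.

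Let $\tilde H$ be the group of kernels of autoequivalences of $\Db(E\times E)$ equipped with a linearisation for the diagonal action of $\mu_3$. As $H^2(\mu_3,\IC^*)=0$, Ploog's theorem \cite[Theorem 6]{Ploog} gives a surjection $\tilde H\to H$ with kernel of order three, and a homomorphism $\tilde H\to\Aut(\sF_0)$. Both preserve the central element $\Sigma$. Hence $\Sigma^2\chi\in[\tilde H,\tilde H]$ for some $\chi$ with $\chi^3=1$, and we take the third power.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coefficients}]
For a tuple of elements of a group, put $w(x_1,\ldots,x_s)=(x_1\cdots x_s)^{-1}x_s\cdots x_1$. Appending the three entries $(x_1\cdots x_s)^{-1},b,c$ multiplies $w$ from the left by $c^{-1}b^{-1}cb$, and appending the entry $1$ does not change $w$. So every product of commutators is a value of $w$ on tuples of any large length. By Lemma~\ref{lem:commutator}, there are an even number $n>0$ and elements $x_i\in\Aut(\sF_0)$ with
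\[ w(x_1,\ldots,x_r)=\Sigma^{-6}, \qquad r=3n+1. \]
Put $\sF=\sF_0^{\otimes n}$ and $\Psi_i=x_i^{\otimes n}$. Then $w(\Psi_1,\ldots,\Psi_r)=\Sigma^{-6n}=\Sigma^{2-2r}$, which is (iii). The category $\sF$ has a full exceptional collection by Lemma~\ref{lem:rational}. It is the derived category of a connected smooth proper orbifold with trivial generic stabiliser. The kernel of its identity functor is a sheaf with only scalar endomorphisms, which gives (i). Finally, use the Euler form $\chi$ of $\sF_0$ to define
\[ \lambda(v_1\otimes\cdots\otimes v_n)=\chi(v_1,v_2)\,\chi(v_3,v_4)\cdots\chi(v_{n-1},v_n). \]
This satisfies (ii), and it takes the value $1$ on the tensor power of an exceptional object.
\end{proof}


\section{A category of pairs of filtered objects} \label{sec:filtered}

\begin{setup} \label{setup}
Fix $\sF$, $r$, $\Psi_i$ and $\lambda$ as in Proposition~\ref{prop:coefficients}. Let $B$ be the path algebra of the quiver $1\rightleftarrows2$ modulo both paths of length two, with simple modules $S_1$ and $S_2$. Put
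\[ \sA=\sF\otimes\Db(B), \qquad \sN=\sF\otimes\per(B), \qquad \sW=\sA/\sN=\sF\otimes\Dsg(B). \]
Define $\delta\colon K_0(\sA)\to\IZ$ by $\delta(v_1\otimes[S_1]+v_2\otimes[S_2])=\lambda(v_1)-\lambda(v_2)$.
\end{setup}

The algebra $B$ is self-injective, so $\Dsg(B)$ is its stable module category. The Grothendieck group of the latter is generated by $[S_1]$ and $[S_2]$ with the single relation $[S_1]+[S_2]=0$. Hence $K_0(\sA)\to K_0(\sW)$ is surjective, and $\delta$ descends to a surjection $\delta\colon K_0(\sW)\to\IZ$. The aim of this section is the following statement.

\begin{proposition} \label{prop:cap}
There is a proper category $\sC$ with a full exceptional collection, containing $\sN$ as a thick subcategory, and a functor $\kappa\colon\sC\to\sA$ extending the inclusion of $\sN$, such that:
\begin{itemize}
\item[(i)] $\sC\cong\sC/\sN\times_\sW\sA$;
\item[(ii)] $\delta$ vanishes on the image of $K_0(\sC/\sN)\to K_0(\sW)$.
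\end{itemize}
\end{proposition}

\subsection{The category}
A \emph{filtered object} of $\sF$ is a diagram $V=(V_1\to V_2\to\cdots\to V_r)$. We set $V_0=0$, write $V_j/V_i$ for the cone of $V_i\to V_j$, and put $\gr_iV=V_i/V_{i-1}$. Let $\Phi_i=\Psi_i$ for odd $i$ and $\Phi_i=\Psi_i^{-1}$ for even $i$. We define $\sC$ to be the category of pairs $c=(V,V')$ of filtered objects, together with isomorphisms
\[ \Phi_i(\gr_iV)\cong\gr_iV' \qquad\text{for } i=1,\ldots,r. \]
This is a fibre product over $\sF^r$ of two copies of the category of filtered objects, so it is proper. Let $t,t'\colon\sC\to\sF$ be the functors $t(c)=V_r$ and $t'(c)=V'_r$. Proposition~\ref{prop:coefficients}(ii) gives
\begin{equation} \label{eq:equal}
\lambda(tc)=\sum_i\lambda(\gr_iV)=\sum_i\lambda(\gr_iV')=\lambda(t'c).
\end{equation}

For $x\in\sF$, let $e_i(x)$ be the filtered object which is zero in positions $j<i$ and constant equal to $x$ in positions $j\geq i$. We have $\rhom(e_ix,V)=\rhom(x,V_i)$ and $\rhom(V,e_ix)=\rhom(V_r/V_{i-1},x)$. Hence the objects $\varepsilon_i(x)=(e_ix,e_i\Phi_ix)$ of $\sC$ satisfy
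\begin{align}
\rhom(\varepsilon_ix,c) &= \rhom\bigl(x,\; V_i\times_{\gr_iV}\Phi_i^{-1}V'_i\bigr), \label{eq:from} \\
\rhom(c,\varepsilon_ix) &= \rhom\bigl(V_r/V_{i-1}\sqcup_{\gr_iV}\Phi_i^{-1}(V'_r/V'_{i-1}),\; x\bigr). \label{eq:to}
\end{align}

\begin{lemma} \label{lem:exceptional}
The objects $\varepsilon_i(x)$ generate $\sC$, and $\sC$ has a full exceptional collection.
\end{lemma}

\begin{proof}
By \eqref{eq:from}, each $\varepsilon_i$ is fully faithful and $\rhom(\varepsilon_ix,\varepsilon_jy)=0$ for $j>i$. If $V_j=0$ for all $j<i$, then the same holds for $V'$, and \eqref{eq:from} gives a morphism $\varepsilon_i(V_i)\to c$ whose cone vanishes in positions $j\leq i$. So $\sC$ has a semi-orthogonal decomposition into $r$ copies of $\sF$.
\end{proof}

\subsection{A cycle of adjoint functors}

\begin{lemma} \label{lem:adjoints}
There are functors $\alpha,\beta\colon\sF\to\sC$ and $u\colon\sC\to\sF$ with adjunctions
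\[ t\dashv\alpha\dashv u\dashv\beta\dashv t, \]
such that $t\alpha$, $u\alpha$, $t\beta$ and $u\beta$ are all isomorphic to the identity. Moreover, $\alpha\not\cong\beta$, and $\lambda(uc)=\lambda(tc)$ for all $c\in\sC$.
\end{lemma}

\begin{proof}
For $y\in\sF$, put $y_i=\Sigma^{i-1}\Psi_i\cdots\Psi_1y$. Define $\alpha(y)=(V,V')$ by
\[ \begin{array}{ccccccccccccc}
V\colon  & y   &\to& y\oplus y_2 &\to& y   &\to& y\oplus y_4 &\to&\cdots&\to& y, \\
V'\colon & y_1 &\to& 0           &\to& y_3 &\to& 0           &\to&\cdots&\to& y_r,
\end{array} \]
where the maps in the first row are inclusions and projections. The pair $(\gr_iV,\gr_iV')$ is $(y,y_1)$ for $i=1$, it is $(y_i,\Sigma y_{i-1})$ for even $i$, and it is $(\Sigma y_{i-1},y_i)$ for odd $i>1$. In each case the second entry is $\Phi_i$ of the first. So $\alpha$ is a functor to $\sC$, with
\[ t\alpha=\id, \qquad t'\alpha=\Theta:=\Sigma^{r-1}\Psi_r\cdots\Psi_1. \]
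We claim that $t$ and $t'$ induce quasi-isomorphisms
\[ \rhom(c,\alpha y)\cong\rhom(tc,y) \qquad\text{and}\qquad \rhom(\alpha y,c)\cong\rhom(\Theta y,t'c). \]
It suffices to treat $c=\varepsilon_i(x)$. We use that $V'_j=0$ for even $j$ and that $V_j\to V_r$ is an isomorphism for odd $j$. The fibre product in \eqref{eq:from} is $V_i$ for odd $i$, because $V'_i=\gr_iV'$, and it is $V_{i-1}$ for even $i$, because $V'_i=0$. In both cases it maps isomorphically to $V_r$, which proves the first claim. Now consider the pushout in \eqref{eq:to}. For odd $i$, the map $\gr_iV\to V_r/V_{i-1}$ is an isomorphism, so the pushout is $\Phi_i^{-1}(V'_r/V'_{i-1})$. For even $i$, we have $V_r/V_{i-1}=0$, so it is $\Phi_i^{-1}(V'_r/V'_i)$. In both cases $\Phi_i^{-1}V'_r$ maps isomorphically to it, which proves the second claim.

Exchanging the roles of $V$ and $V'$ replaces each $\Psi_i$ by its inverse. We obtain a functor $\alpha'$ with $t'\alpha'=\id$ and $t\alpha'=\Theta':=\Sigma^{r-1}(\Psi_1\cdots\Psi_r)^{-1}$, such that
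\[ \rhom(c,\alpha'y)\cong\rhom(t'c,y) \qquad\text{and}\qquad \rhom(\alpha'y,c)\cong\rhom(\Theta'y,tc). \]
Proposition~\ref{prop:coefficients}(iii) says precisely that $\Theta'\Theta\cong\id$. Hence $\beta=\alpha'\Theta$ and $u=\Theta^{-1}t'$ have the stated adjunctions and composites. The functors $\alpha$ and $\beta$ are not isomorphic because the entry $V'_2$ vanishes for $\alpha$ and not for $\beta$. The last statement follows from \eqref{eq:equal}, as $r-1$ is even.
\end{proof}

\begin{remark}
For $r=3$ and trivial coefficients, $\sC$ is the derived category of Bondal's quiver from \cite{Kuznetsov}, and $\alpha,\alpha'$ give an exceptional cycle in the sense of \cite{BPP2}. In that case $\Theta'\Theta=\Sigma^4$. The only purpose of Section~\ref{sec:coefficients} is to remove this suspension.
\end{remark}

\subsection{Proof of Proposition~\ref{prop:cap}}

\begin{proof}
We embed $\sN$, define $\kappa$, and then check the two assertions.

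\medskip\noindent
\emph{Step 1.}
Put $\gamma=\alpha\oplus\beta$. Its right adjoint is $u\oplus t$, and $(u\oplus t)\gamma\cong\id^{\oplus4}$. By Proposition~\ref{prop:coefficients}(i), the endomorphism dg algebra of the functor $\gamma$ has no negative cohomology, and in degree zero each of the four morphism spaces between $\alpha$ and $\beta$ is one-dimensional. Since $\alpha\not\cong\beta$, the compositions $\alpha\to\beta\to\alpha$ and $\beta\to\alpha\to\beta$ vanish. So the subalgebra $\tau_{\leq0}\rhom(\gamma,\gamma)$ is quasi-isomorphic to $B$. Its action on $\gamma$ defines a functor
\[ \sN=\sF\otimes\per(B)\too\sC, \qquad y\otimes B\mapsto\gamma(y), \]
where the vertices $1$ and $2$ correspond to $\alpha$ and $\beta$. By adjunction $B=\Hom^0(\id,(u\oplus t)\gamma)$, and the evaluation $B\otimes\id\to(u\oplus t)\gamma$ is an isomorphism. Hence $\rhom(x,y)\otimes B\to\rhom(\gamma x,\gamma y)$ is a quasi-isomorphism, and the functor is fully faithful. We identify $\sN$ with its image.

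\medskip\noindent
\emph{Step 2.}
As $\sF$ is proper with a full exceptional collection, $\sA$ is the category of those dg modules over $\sN$ whose values have finite-dimensional total cohomology. Define $\kappa(c)=\rhom(-,c)|_\sN$. The restrictions of this module along $\alpha$ and $\beta$ are represented by $uc$ and $tc$. Therefore $[\kappa c]=[uc]\otimes[S_1]+[tc]\otimes[S_2]$, and Lemma~\ref{lem:adjoints} gives $\delta\circ\kappa=0$.

\medskip\noindent
\emph{Step 3.}
For (i) we verify the hypothesis of Lemma~\ref{lem:pullback}. The functor $\kappa$ preserves $\rhom(n,c)$ by Yoneda's lemma. The categories $\sC$ and $\sF$ have Serre functors $\mathbb{S}$, and the adjunctions give
\[ \rhom(\alpha y,c)^*\cong\rhom(y,uc)^*\cong\rhom(uc,\mathbb{S}y)\cong\rhom(c,\beta\mathbb{S}y). \]
So $\mathbb{S}\alpha\cong\beta\mathbb{S}$, and likewise $\mathbb{S}\beta\cong\alpha\mathbb{S}$. Hence every $n\in\sN$ has the form $\mathbb{S}m$ with $m\in\sN$. Then $\kappa n=\rhom(m,-)^*$, and for this module $\rhom_\sA(\kappa c,\kappa n)\cong(\kappa c)(m)^*$. The composition
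\[ \rhom(c,\mathbb{S}m)\too\rhom_\sA(\kappa c,\kappa\mathbb{S}m)\cong\rhom(m,c)^* \]
is Serre duality. Thus $\kappa$ preserves $\rhom(c,n)$ as well.

\medskip\noindent
\emph{Step 4.}
For (ii), let $e\in K_0(\sC/\sN)$. Choose $a\in K_0(\sA)$ with the same image in $K_0(\sW)$. By \eqref{eq:MV}, the pair $(e,a)$ comes from $K_0(\sC)$. So $\delta(a)=0$ by Step 2.
\end{proof}


\section{A nodal orbifold curve and Theorem~\ref{thm:cyclic}} \label{sec:gluing}

\begin{setup}
Let $p$ be a prime. Let $\tilde Y$ be the nodal curve obtained by gluing two copies of $\IP^1$ along the set $\mu_p$ of $p$-th roots of unity. The group $\mu_p$ acts on $\tilde Y$ by rotating both components, and we put $Y=[\tilde Y/\mu_p]$. The coarse moduli space $Z$ consists of two projective lines meeting in one node. The map $\pi\colon Y\to Z$ is an isomorphism outside the four smooth points given by $0$ and $\infty$ on the two components. Let $G\cong\IZ/p$ be the character group of $\mu_p$. It acts on $\coh(Y)$, and hence on $\Db(Y)$, by twisting linearisations.
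\end{setup}

Write $\cO(a,b)$ for the line bundle of bidegree $(a,b)$ on $Z$, and put $Q=\cO(-1,0)\oplus\cO(0,-1)$. If $a,b\geq-1$ and $(a,b)\neq(-1,-1)$, then $\cO(a,b)$ has $a+b+1$ independent sections and no higher cohomology. It follows that $\End(Q)\cong B$.

\begin{lemma} \label{lem:curve}
The functor $\rho=\rhom(Q,\pi_*-)\colon\Db(Y)\to\Db(B)$ is a projection. Its kernel consists of perfect complexes, and it induces an equivalence $\Dsg(Y)\cong\Dsg(B)$.
\end{lemma}

\begin{proof}
The functor $\pi_*$ is exact on sheaves and has the fully faithful left adjoint $\pi^*$. Its kernel is generated by the skyscraper sheaves at the four orbifold points, twisted by non-trivial characters, and these form an exceptional collection. So $\pi_*$ is a projection.

Let $\omega=\cO(-1,-1)$. The bundle $\omega\oplus Q$ has no higher self-extensions. It generates the skyscraper sheaves of smooth points on both components, hence all line bundles, hence $\per(Z)$. Thus it is a tilting bundle, and $\Db(Z)\cong\Db(\End(\omega\oplus Q))$; see \cite{Burban} or \cite[Theorem 7.6]{HV}. Under this equivalence $\rhom(Q,-)$ is restriction to the corner algebra $B$. As $\rhom(Q,\omega)=0$, the object $\omega$ corresponds to a simple projective module, and restriction is the quotient by $\sod{\omega}$. This subcategory is admissible, because $\omega$ is an exceptional perfect complex on a proper Gorenstein curve. So $\rhom(Q,-)$ is a projection too.

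The last statement holds because $\per(Y)$ is generated by $\ker\rho$ and $\pi^*Q$.
\end{proof}

Now put $\sU=\sF\otimes\Db(Y)$ and $\sP=\sF\otimes\per(Y)$, with $G$ acting on the second factors. Lemma~\ref{lem:curve} gives a projection $\rho\colon\sU\to\sA$, which induces an equivalence $\sU/\sP\cong\sW$. Note that $\rho$ is not equivariant.

\begin{lemma} \label{lem:action}
\mbox{}
\begin{itemize}
\item[(i)] The induced action of $G$ on $\sU/\sP\cong\sW$ is isomorphic to the trivial action.
\item[(ii)] If $v\in K_0(\sU)$ is $G$-invariant, then $p$ divides $\delta(\rho v)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $R$ be the completed local ring of $\tilde Y$ at the node $1$. The functor $\Db(Y)\to\Db(\tilde Y)\to\Db(R)$ forgets linearisations, so it is equivariant for the trivial action on $\Db(R)$. The ring $R$ is also the completed local ring of $Z$ at its only singular point. Idempotent completed singularity categories depend only on the formal neighbourhood of the singular locus \cite[Theorem 2.10]{Orlov-completion}. Hence the induced equivariant functor $\Dsg(Y)\cong\Dsg(Z)\to\Dsg(R)$ is an equivalence. Now tensor with $\sF$.

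(ii) The class $x=(\lambda\otimes\id)(v)\in K_0(\Db(Y))$ is invariant, and
\[ \delta(\rho v)=\chi(\cO(-1,0),\pi_*x)-\chi(\cO(0,-1),\pi_*x) \]
is the difference of the ranks of $x$ on the two components. Each rank is the dimension of the derived fibre of $x$ at an orbifold point. This fibre is a virtual representation of $\mu_p$ which is unchanged by all character twists, so it is a multiple of the regular representation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Let $\sC$ be the category of Proposition~\ref{prop:cap}, and let $G$ act trivially on $\sC/\sN$ and on $\sW$. By Lemma~\ref{lem:action}(i), both functors in $\sC/\sN\to\sW\leftarrow\sU$ are equivariant. So $G$ acts on
\[ \sD:=\sC/\sN\times_\sW\sU. \]

We first forget the action. Since $\sU\to\sW$ factors through $\rho$, Proposition~\ref{prop:cap}(i) gives
\[ \sD\cong(\sC/\sN\times_\sW\sA)\times_\sA\sU\cong\sC\times_\sA\sU. \]
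By Lemma~\ref{lem:projection}(i), $\sD\to\sC$ is a projection with kernel $\ker\rho$. Thus $\sD$ has a full exceptional collection. Morphisms to and from objects of $\ker\rho$ are computed in $\sU$. They are finite-dimensional, because $\ker\rho\subset\sP$ and $Y$ is proper and Gorenstein. As $\sC$ is proper, so is $\sD$.

The equivariant functor $\sD\to\sC/\sN$ is the composition of the quotient functors $\sD\to\sC\to\sC/\sN$, and its kernel is $\sP$. By Lemma~\ref{lem:equivariant}(i), we have $\sD^G/\sP^G\cong(\sC/\sN)^G$ and $\sU^G/\sP^G\cong\sW^G$. Applying \eqref{eq:MV} to $\sD^G\to\sU^G$ gives an exact sequence
\[ K_0((\sC/\sN)^G)\oplus K_0(\sU^G)\too K_0(\sW^G)\too K_{-1}(\sD^G). \]
Consider the composition
\[ K_0(\sW^G)\too K_0(\sW)\stackrel{\delta}{\too}\IZ\too\IZ/p. \]
It is surjective, since every object of $\sW$ has a trivial linearisation. It vanishes on the image of $K_0((\sC/\sN)^G)$ by Proposition~\ref{prop:cap}(ii), and on the image of $K_0(\sU^G)$ by Lemma~\ref{lem:action}(ii). So the first map of the exact sequence is not surjective, and $K_{-1}(\sD^G)\neq0$.
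\end{proof}


\section{Removing negative extensions and Theorem~\ref{thm:tilting}} \label{sec:tilting}

\noindent
Recall that a generator $M$ of a category is \emph{silting} if $\Hom^i(M,M)=0$ for $i>0$. We say that it has \emph{depth at most $a$} if also $\Hom^i(M,M)=0$ for $i<-a$. Tilting objects are the silting objects of depth zero.

We begin with a statement that involves no group. It is a finite version of the familiar presentation of a homotopy category as the stable category of a Frobenius category of complexes \cite{Happel}.

\begin{lemma} \label{lem:lift}
Let $\sT$ be a proper category with a full exceptional collection, and let $\cS$ be a finite set of objects containing a generator. Then there are a proper category $\hat\sT$, a projection $f\colon\hat\sT\to\sT$, a generator $J$ of $\ker f$ and objects $\hat s$ with $f(\hat s)\cong s$ for $s\in\cS$, such that:
\begin{itemize}
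\item[(i)] $\rhom(J,J)$, $\rhom(J,\hat s)$ and $\rhom(\hat s,J)$ have cohomology only in degree zero;
\item[(ii)] $\Hom^i(\hat s,\hat s)=0$ for $i<0$;
\item[(iii)] $\Hom^i(\hat s,\hat s)\to\Hom^i(s,s)$ is surjective for $i=0$ and bijective for $i>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The exceptional collection has a strict model with objects $P_1,\ldots,P_m$, in which all morphism complexes are finite-dimensional, $\rhom(P_i,P_i)=\IC$, and $\rhom(P_i,P_j)=0$ for $i>j$. Indeed, one takes the enveloping dg category of a minimal $A_\infty$-model; see \cite{Bodzenta}. We represent $\sT$ by the dg category $\cB$ of twisted complexes over this model. Let $\cB^+\subset\cB$ be the dg subcategory with the same objects and with the brutally truncated morphism complexes
\[ \rhom^+(x,y)=\sigma_{\geq0}\rhom(x,y). \]
Its degree zero cohomology consists of all closed maps of degree zero, and in positive degrees it has the cohomology of $\cB$. In particular, $\rhom^+(x,y)$ has cohomology only in degree zero if $x$ or $y$ is contractible in $\cB$.

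Let $\cJ$ be the set of contractible objects $C_{ij}=\cone(\id_{\Sigma^jP_i})$. Closed maps $y\to\cone(\id_x)$ correspond to arbitrary graded maps $y\to x$ of degree zero. So $\cone(\id_x)$ depends only on the graded object underlying $x$, and it is a direct sum of objects of $\cJ$.

\medskip\noindent
\emph{Step 1. The functor $\cB^+/\cJ\to\cB$ is fully faithful.}
Fix $y$. The $\cB^+$-module $\rhom(-,y)$ is acyclic on $\cJ$. It is the union of the submodules $M_k=\sigma_{\geq-k}\rhom(-,y)$ for $k\geq0$, where $M_0$ is the module represented by $y$. The cone of $M_{k-1}\to M_k$ is a suspension of the module represented by $\cone(\id_{\Sigma^{-k}y})$. Hence the cone of $M_0\to\rhom(-,y)$ lies in the localising subcategory generated by $\cJ$. This identifies $\rhom(-,y)$ with the localisation of $M_0$ away from $\cJ$, as claimed.

\medskip\noindent
\emph{Step 2. A finite part of $\cJ$ suffices.}
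There is a constant $d$ such that a non-zero closed map $C_{ij}\to C_{i'j'}$ exists only if $i<i'$ and $|j-j'|\leq d$, or if $i=i'$ and $j'\in\{j,j+1\}$. Closed endomorphisms of $C_{ij}$ are scalars. So these maps generate a partial order on $\cJ$. Its intervals are finite, since along a chain the index $j$ can decrease by at most $md$ in total.

Only finitely many objects of $\cJ$ have a non-zero closed map to or from an object of $\cS$. Let $\Omega$ be their convex hull in the partial order; this is a finite set. For $x,y\in\cS$, the morphism complex in $\cB^+/\cJ$ is the cone of
\[ \rhom^+(\cJ,y)\otimes^{L}_{\cJ}\rhom^+(x,\cJ)\too\rhom^+(x,y); \]
see \cite{Drinfeld}. In the bar complex computing the left-hand side, a chain $x\to C_0\to\cdots\to C_l\to y$ contributes an acyclic term unless all $C_k$ lie in $\Omega$. Hence replacing $\cJ$ by $\Omega$ does not change this morphism complex up to quasi-isomorphism.

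\medskip\noindent
\emph{Step 3. Conclusion.}
Let $\hat\sT$ be the category of perfect modules over the full dg subcategory $\cS\cup\Omega$ of $\cB^+$. It is proper. Let $f$ be induced by $\cB^+\subset\cB$, let $\hat s$ be the module represented by $s$, and let $J$ be the sum of the objects in $\Omega$. These objects form an exceptional collection, so $\sod{J}$ is admissible. By Steps 1 and 2, $f$ induces a fully faithful functor $\hat\sT/\sod{J}\to\sT$, and this is an equivalence because $\cS$ contains a generator. Thus $f$ is a projection with kernel $\sod{J}$. Properties (i)--(iii) follow from the description of the cohomology of $\rhom^+$.
\end{proof}

The group need not act on $\hat\sT$. We restore the symmetry by using one copy of $\hat\sT$ for each group element. Negative extensions then reappear, but one degree higher.

\begin{lemma} \label{lem:depth}
Let $G$ act on a proper category $\sT$ with a full exceptional collection, and let $M$ be a silting object of depth at most $a$, where $a\geq1$. Then there is an equivariant projection $\sT'\to\sT$ such that $\sT'$ is proper and has a silting object of depth at most $a-1$.
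\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:lift} to $\cS=\{gM\mid g\in G\}$, and write $M_g$ for the lift of $gM$. Let $G$ act on $\prod_G\sT$ and on $\prod_G\hat\sT$ by permuting the factors. The functor $\sT\to\prod_G\sT$, $x\mapsto(gx)_g$, is equivariant, being the unit of the coinduction adjunction. So $G$ acts on
\[ \sT'=\sT\times_{\prod_G\sT}\textstyle\prod_G\hat\sT. \]
This is a fibre product of proper categories, hence proper. By Lemma~\ref{lem:projection}(i), $\sT'\to\sT$ is an equivariant projection. Its kernel is generated by one copy $J_g$ of $J$ for each $g\in G$. Therefore, with $\tilde M=(M,(M_g)_g)$, the object $M'=\tilde M\oplus\bigoplus_gJ_g$ generates $\sT'$.

By Lemma~\ref{lem:lift}(i), morphisms between $J_g$ and $M'$, in either direction, are concentrated in degree zero. It remains to consider $\tilde M$. Let $F_g$ be the fibre of $\rhom(M_g,M_g)\to\rhom(gM,gM)$. Projecting to the factor $g=1$ gives a triangle
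\[ \bigoplus_{g\neq1}F_g\too\rhom(\tilde M,\tilde M)\too\rhom(M_1,M_1)\too\Sigma\bigoplus_{g\neq1}F_g. \]
Each $gM$ is silting of depth at most $a$. By Lemma~\ref{lem:lift}(ii) and (iii), $\rhom(M_g,M_g)$ has cohomology only in degree zero, and this surjects onto $\Hom^0(gM,gM)$. Hence $F_g$ has cohomology only in degrees $1-a,\ldots,0$, and the same holds for $\rhom(\tilde M,\tilde M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tilting}]
The sum of suitable suspensions of the objects of the exceptional collection is silting, and it has finite depth because $\sT$ is proper. Applying Lemma~\ref{lem:depth} finitely many times, we get an equivariant projection $f\colon\sT'\to\sT$, where $\sT'$ is proper and has a tilting object. So $\sT'\cong\per(\Lambda)$ for a finite-dimensional algebra $\Lambda$. A proper category with a full exceptional collection is smooth. Hence $\Lambda$ has finite global dimension, and $\sT'\cong\Db(\Lambda)$. The required subcategory is ${}^\perp\ker f$; it is admissible because it is generated by an exceptional collection.
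\end{proof}


\section{Free actions on t-structures and Theorem~\ref{thm:main}} \label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $G\neq1$. For each subgroup $P\subset G$ of prime order, Theorem~\ref{thm:cyclic} provides a category $\sD_P$ with an action of $P$ such that $K_{-1}(\sD_P^P)\neq0$. The group $G$ acts on the coinduced category, which is a product of $[G:P]$ copies of $\sD_P$. Let $\sT$ be the product of these coinduced categories over all $P$. It is proper and has a full exceptional collection. The proof of Theorem~\ref{thm:tilting} gives an equivariant projection $\Db(\Lambda)\to\sT$.

Let $H\neq1$ be a subgroup of $G$, and choose $P\subset H$ of prime order. As a category with $H$-action, $\sT$ has the category coinduced from $P$ to $H$ by $\sD_P$ as a direct factor. Therefore $\sD_P^P$ is a direct factor of $\sT^H$. By Lemma~\ref{lem:projection}(ii),
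\begin{equation} \label{eq:nonzero}
K_{-1}(\Db(\Lambda)^H)\neq0.
\end{equation}
Now (b) follows from Theorem~\ref{thm:AGH}. For (a), apply (b) and Lemma~\ref{lem:equivariant}(ii) to the subgroup generated by $g$.
\end{proof}

\subsection*{Application to averaging}
We order t-structures by inclusion of aisles.

\begin{corollary} \label{cor:consequences}
Consider the action on $\Db(\Lambda)$ just constructed, and let $H\neq1$ be a subgroup of $G$.
\begin{itemize}
\item[(i)] For every bounded t-structure $(\sX,\sY)$, the t-structures $(h\sX,h\sY)$ with $h\in H$ have neither a least upper bound nor a greatest lower bound. In particular, neither the extension closure nor the intersection of the aisles $h\sX$ is an aisle.
\item[(ii)] The group $H$ fixes no stability condition and no isomorphism class of silting objects.
\item[(iii)] If a category with $H$-action contains $\Db(\Lambda)$ as an invariant admissible subcategory, compatibly with the actions, then it has no invariant bounded t-structure.
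\end{itemize}
\end{corollary}

\begin{proof}
(i) There are finitely many simple $\Lambda$-modules, so every bounded aisle lies between two suspensions of the standard aisle. Hence a least upper or greatest lower bound of the orbit would be bounded. It would also be invariant, contradicting Theorem~\ref{thm:main}.

(ii) A stability condition has a heart. A silting object $M$ defines the bounded aisle $\{x\mid\Hom^i(M,x)=0\text{ for }i>0\}$. Both constructions commute with autoequivalences.

(iii) As in Lemma~\ref{lem:projection}(ii), $\Db(\Lambda)^H$ is a retract of the equivariant category. So the latter has non-zero $K_{-1}$ by \eqref{eq:nonzero}, and we conclude by Theorem~\ref{thm:AGH} and Lemma~\ref{lem:equivariant}(ii).
\end{proof}

\begin{remark}
In the unbounded derived category of all $\Lambda$-modules, the orbit of $\Lambda$ generates an invariant t-structure, in line with the positive result for big categories in \cite[\S2]{BPP}. By Theorem~\ref{thm:main}, its truncation functors cannot preserve $\Db(\Lambda)$ when $G\neq1$.

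Note also that $\Db(\Lambda)^H$ is proper, and that it is smooth, since its diagonal bimodule is a summand of the one induced from $\Db(\Lambda)$. So \eqref{eq:nonzero} is incompatible with the conjectured vanishing of negative K-groups for smooth and proper dg categories, which is usually attributed to Kontsevich.
\end{remark}

\subsection*{Varieties}
The question in \cite{BPP} mentions derived categories of varieties alongside those of algebras, and we have not settled that special case. By \cite{Orlov-gluing}, our categories are admissible subcategories of derived categories of smooth projective varieties, but there is no reason for the actions to extend to the ambient category. Does every finite group action on $\Db(X)$, for a smooth projective variety $X$, preserve a bounded t-structure?


\end{document}
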